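\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Non-uniqueness for supercritical 2D waves]{Non-uniqueness of energy solutions of the 2D defocusing wave equation beyond the Moser--Trudinger growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing equation $\p_t^2u-\Delta u+f(u)=0$ in a bounded planar domain or in the plane. Energy solutions are unique when $f'$ grows at most like $e^{Cu^2}$. We prove that uniqueness fails whenever $f$ grows regularly and $\int^\infty f/f'<\infty$. This covers the growths $e^{|u|^p}$, $p>2$, and $\exp(u^2\log^\beta|u|)$, $\beta>1$. For a dense set of data in the energy space there is a continuum of solutions. All of them are continuous in the energy space, conserve the energy, and are strong limits of smooth solutions. The proof combines the positivity of the fundamental solution with a sequence of focusing waves, each of which can switch off the next one.
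\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Consider the Cauchy problem
\begin{equation}\label{nlw}
\begin{gathered}
(\p_t^2-\Delta)u+f(u)=0\quad\text{in }(0,T)\times\Omega,\\
(u,\p_tu)|_{t=0}=(u_0,u_1),\qquad u|_{\p\Omega}=0,
\end{gathered}
\end{equation}
where $\Omega$ is $\R^d$ or a smooth bounded domain, $u$ is real-valued, and $f$ is odd with $sf(s)\ge0$. With $F(s)=\int_0^sf$, the energy is
\[
E(u,t)=\int_\Omega\big(|\p_tu|^2+|\nabla u|^2+2F(u)\big)\,dx .
\]
By the work of Segal \cite{Se} and Strauss \cite{Sa}, data of finite energy always give rise to a global weak solution. A basic question is whether the data determine the solution.

For $f(u)=|u|^{p-1}u$ and $d\ge3$, the theory depends on the position of $p$ relative to $1+\frac4{d-2}$. Below this exponent, well-posedness is due to Ginibre and Velo \cite{GV}. At this exponent, see Shatah and Struwe \cite{SS} for the whole space and Burq, Lebeau and Planchon \cite{BLP} for domains of $\R^3$. Above it, Lebeau \cite{Le} and Christ, Colliander and Tao \cite{CCT} exhibited strong instabilities, while Struwe \cite{St1} showed that a smooth solution is unique among weak solutions obeying the energy inequality. Blow-up of smooth real solutions in some supercritical cases is the subject of the recent preprints \cite{CIP,SWZ}.

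In dimension two all powers are subcritical, and the borderline growth is exponential. Small data were treated by Nakamura and Ozawa \cite{NO}. Ibrahim, Majdoub and Masmoudi \cite{IMM1} obtained global solutions in the plane up to an explicit energy threshold. Ibrahim and Jrad \cite{IJ} did the same in bounded domains for $f(u)=u(e^{4\pi u^2}-1)$. Above the threshold the flow is not uniformly continuous \cite{IJ,IMM2}. This instability is mild: in the plane, local well-posedness holds for data of any size \cite{IMM2}, and Struwe \cite{St2} proved that smooth solutions are global for $f(u)=ue^{u^2}$. These results do not say at which growth well-posedness in the energy space is really lost, or whether uniqueness is ever lost.

In this paper we show that uniqueness is lost just beyond the growth $e^{Cu^2}$. From now on $d=2$ and $f$ is smooth. We use a strong notion of solution, so that non-uniqueness cannot be blamed on a lack of continuity in time or on a loss of energy.

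\begin{defi}
The energy space $\E$ consists of the pairs $(u_0,u_1)\in H_0^1(\Omega)\times L^2(\Omega)$ with $F(u_0)\in L^1(\Omega)$. It carries the distance
\[
\|u_0-v_0\|_{H^1}+\|u_1-v_1\|_{L^2}+\|F(u_0)-F(v_0)\|_{L^1}.
\]
An \emph{energy solution} on $[0,T]$ is a distributional solution of \eqref{nlw} such that $f(u)\in L^1_{loc}([0,T]\times\Omega)$, $(u,\p_tu)\in C([0,T],\E)$, and $E(u,t)$ is constant.
\end{defi}

The Moser--Trudinger inequality \cite{Mo,Ru} states that
\begin{equation}\label{MT}
\sup\Big\{\int_\Omega(e^{4\pi v^2}-1)\,dx:\ v\in H^1_0(\Omega),\ \|v\|_{H^1}\le1\Big\}<\infty .
\end{equation}
It has the following consequence, which is essentially known (see \cite{IMM2}).

\begin{prop}\label{uniq}
If $|f'(s)|\le Ce^{\alpha s^2}$ for some $C,\alpha>0$, then \eqref{nlw} has at most one energy solution.
\end{prop}

To describe faster growth we introduce $h=f/f'$, the increment of $s$ over which $f(s)$ is roughly multiplied by $e$.

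\begin{defi}
We call $f$ \emph{supercritical} if $f'(s)>0$ for large $s$ and
\begin{gather}
h(s)\to0\quad\text{and}\quad h'(s)\to0\qquad\text{as }s\to+\infty,\tag{H1}\\
\int^{\infty}h(s)\,ds<\infty.\tag{H2}
\end{gather}
\end{defi}

Condition (H1) asks for regular, faster than exponential growth, and it holds for $s(e^{4\pi s^2}-1)$. For that function the integral in (H2) diverges logarithmically. The function $s\exp(s^2\log^\beta(2+s^2))$ is supercritical exactly when $\beta>1$. Iterated exponentials are supercritical. Our main result is the following.

\begin{thm}\label{main}
Let $f$ be supercritical and let $x_0\in\Omega$. There is a dense set of data $(u_0,u_1)\in\E$, smooth away from $x_0$, with the following property. For some $T>0$ there is a family $\mathcal S$ of energy solutions on $[0,T]$ with these data such that:
\begin{enumerate}
\item for every $T'\in(0,T]$, the family $\mathcal S$ contains a continuum of solutions that are pairwise distinct on $[0,T']$;
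\item every $u\in\mathcal S$ is continuous on $[0,T]\times\Omega$ except at the point $(0,x_0)$;
\item every $u\in\mathcal S$ is the limit in $C([0,T],\E)$ of smooth solutions of \eqref{nlw} with data in $C_c^\infty(\Omega)$.
\end{enumerate}
\end{thm}

In particular, non-uniqueness occurs at arbitrarily small energy. By (3), neither approximation by smooth solutions nor the local energy identity selects one solution. We know of no earlier example of non-uniqueness of energy solutions for a defocusing equation of the form \eqref{nlw} in two dimensions. Together with Proposition \ref{uniq}, the theorem identifies the threshold in the natural scale of nonlinearities.

\begin{cor}
Let $f(s)=s\exp\big((1+s^2)^{p/2}\big)$, $p>0$. Energy solutions of \eqref{nlw} are unique for all data if and only if $p\le2$.
\end{cor}

Indeed, $h(s)\sim s^{1-p}/p$ in this case, and $h'(s)\to0$. The solution need not be unbounded initially: it can concentrate at a later time and then branch.

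\begin{thm}\label{branch}
Let $f$ be supercritical. There are data of arbitrarily small energy, with $u_0$ continuous and compactly supported, a time $T>0$, and a continuum of distinct energy solutions on $[0,2T]$ with these data, which coincide and are continuous for $t<T$.
\end{thm}

The proof rests on the following picture. Near a large value $a$, the substitution $u=a+h(a)v$ turns \eqref{nlw} into Liouville's equation $(\p_t^2-\Delta)v+e^v=0$ at the length scale $f'(a)^{-1/2}$. A fixed profile $v$ then costs an energy of order $h(a)^2$. Condition (H2) says precisely that this cost can be paid at every dyadic scale.

We choose data whose free evolution stays just below the level where the nonlinearity acts, except near a sequence of times $R^{-n}$. At each of these times a large array of small waves comes to a focus. Since the fundamental solution is positive, the nonlinear term created by an array lowers $u$ in its future. If the array has enough foci, $u$ is lowered so much that the following array creates almost nothing. Thus an array acts if and only if the preceding one did not. There is no first array, so both parities are possible.

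The idea of obtaining two solutions from an alternation between even and odd scales comes from the work of Palasek \cite{Pa} and of Coiculescu and Palasek \cite{CP} on the Navier--Stokes equations and a dyadic model of them. The mechanism producing the alternation is different here. To keep the waves of one array from adding up at unwanted points, we use Jarn\'ik's argument \cite{Ja} for counting lattice points near a convex curve.

\begin{rem}
(a) Our solutions vanish near $\p\Omega$, so they also give non-uniqueness for the Neumann problem. Continuing them past time $T$ by \cite{Sa} gives distinct global weak solutions satisfying the energy inequality.

(b) We do not settle the growths lying between Proposition \ref{uniq} and (H2), such as $\exp(u^2\log|u|)$. We also make no claim about smooth data.
\end{rem}

Section 2 fixes the notation and records the consequences of (H1) and (H2). Section 3 contains the linear estimates and the construction of the arrays. Proposition \ref{uniq} is proved in Section 4. In Section 5 we solve the equation when only finitely many arrays are present. Theorems \ref{main} and \ref{branch} are proved in Section 6.

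\section{Notation}
We take $x_0=0$ and write $z=(t,x)$, with Euclidean norm $|z|$. A \emph{free wave} is a solution of $(\p_t^2-\Delta)v=0$. The forward fundamental solution is
\[
G(t,x)=\frac{1}{2\pi\sqrt{t^2-|x|^2}}\quad\text{if }t>|x|,\qquad G(t,x)=0\quad\text{otherwise}.
\]
In convolutions with $G$, sources are extended by zero to $t<0$. For small $r_*>0$ and $0\le\rho\le r_*$, put
\[
\K=\{(t,x):\ t\ge0,\ t+|x|\le r_*\},\qquad \ell=\ell(z)=t+|x|+\rho .
\]
If $z\in\K$ and $z'$ lies in the backward cone of $z$, with $t'\ge0$, then $z'\in\K$ and $\ell(z')\le\ell(z)$.

Except in Section 4, $f$ satisfies (H1). We fix $s_0$ such that $f,f'>0$ on $[s_0,\infty)$. Let $\kappa\in(0,1]$ be a constant, to be chosen in Section 6. Since
\[
(\log f')'=(1-h')/h,
\]
the function $f'$ eventually increases to infinity. For small $r>0$ we can therefore define smooth functions $a$ and $\e$ by
\[
f'(a(r))=\kappa r^{-2},\qquad \e(r)=h(a(r)).
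\]
As $r$ decreases to $0$, $a(r)$ increases to infinity and $\e(r)\to0$.

\begin{lem}\label{scale}
As $r\to0$, we have $ra'(r)/\e(r)\to-2$ and $r\e'(r)/\e(r)\to0$. Moreover, uniformly for $v$ in bounded sets,
\begin{equation}\label{liou}
f(a+\e v)=\kappa\,\e\, r^{-2}e^{v+o(1)},\qquad F(a+\e v)=\kappa\,\e^2r^{-2}e^{v+o(1)}.
\end{equation}
If \textup{(H2)} holds, then
\begin{equation}\label{finite}
\int_0\e(r)^2\,\frac{dr}r<\infty\qquad\text{and}\qquad a(r)^2=o(|\log r|).
\end{equation}
\end{lem}

\begin{proof}
Differentiating the definition of $a$ gives $ra'=-2\e/(1-h'(a))$. Together with $\e'=h'(a)a'$, this proves the two limits. By (H1) and the mean value theorem, $h(a+\e v)/\e\to1$. Hence
\[
\log\frac{f(a+\e v)}{f(a)}=\int_0^v\frac{\e\,dv'}{h(a+\e v')}=v+o(1),
\]
while $f(a)=\e f'(a)=\kappa\e r^{-2}$. Since $(hf)'=(1+h')f$, we have $F\sim hf$ at infinity. This proves \eqref{liou}.

The substitution $s=a(r)$ turns the integral in \eqref{finite} into $\frac12\int^\infty h(1-h')\,ds$, which is finite under (H2). Finally, for small $r<r'$, the Cauchy--Schwarz inequality gives
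\[
a(r)-a(r')\le3\Big(\int_0^{r'}\e(\varrho)^2\,\frac{d\varrho}{\varrho}\Big)^{1/2}|\log r|^{1/2}.
\]
Letting $r\to0$ and then $r'\to0$ proves the last assertion.
\end{proof}

In particular, for every $\gamma>0$ and all sufficiently small $r,r'$,
\begin{equation}\label{slow}
\e(r')\le\e(r)\max(r/r',\,r'/r)^{\gamma}.
\end{equation}
Also, $\e(r)/r$ is decreasing for small $r$.

The radius $r_*$ is always chosen last. A constant is called \emph{absolute} if it depends on none of the parameters, provided $r_*$ is small enough in terms of $f$, $\kappa$ and the objects $R,\psi$ introduced in Section 5. The constants denoted by $C$ or $c$ are absolute unless stated otherwise.

\section{Linear estimates}
We begin with a bound for Duhamel's integral.

\begin{lem}
For all $z\in\R^3$ and $\varrho>0$,
\begin{equation}\label{ball}
\int_{|z'|\le\varrho}G(z-z')\,dz'\le C\varrho^{5/2}(\varrho+|z|)^{-1/2}.
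\end{equation}
Consequently,
\begin{equation}\label{duh}
G*\big(\e(\ell)\ell^{-2}\big)\le C\e(\ell)\qquad\text{on }\K\setminus\{0\}.
\end{equation}
\end{lem}

\begin{proof}
If $|z|\le4\varrho$, use $\int G(t,x)\,dx=t$ for $t>0$. If $|z|>4\varrho$, then on the support of the integrand
\[
G(z-z')\le C|z|^{-1/2}(t-t'-|x-x'|)^{-1/2}.
\]
Integrating first in $t'$ and then in $x'$ gives \eqref{ball}.

For \eqref{duh}, fix $z$ and write $\ell=\ell(z)$. Split the backward cone of $z$ into the sets where $2^{-k-1}\ell<\ell(z')\le2^{-k}\ell$, $k\ge0$. The $k$-th set lies in the ball $|z'|\le2^{-k}\ell$. By \eqref{slow}, the source on it is at most $C\e(\ell)\ell^{-2}2^{9k/4}$. If this set is nonempty and $k\ge1$, then $\rho\le\ell/2$, so $|z|\ge\ell/3$. Thus, by \eqref{ball}, its contribution is at most $C\e(\ell)2^{-k/4}$ for every $k\ge0$. We sum over $k$.
\end{proof}

Next we construct a free wave that follows the level $a$. Fix a smooth function $m$ on $\R^2$ with
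\[
m(x)=|x|\ \text{ for }|x|\ge1,\qquad \max(|x|,\tfrac12)\le m(x)\le|x|+1,\qquad|\nabla m|\le1 .
\]
Put $m_\rho(x)=\rho\,m(x/\rho)$ and $m_0(x)=|x|$. Let $b_\rho$ be the free wave in $\K$ with data $(a(m_\rho),0)$. It is smooth for $\rho>0$.

\begin{lem}\label{base}
We have $|b_\rho-a(\ell)|\le C\e(\ell)$ on $\K\setminus\{0\}$. As $\rho\to0$, $b_\rho\to b_0$ locally uniformly on $\K\setminus\{0\}$.
\end{lem}

\begin{proof}
Write $g=a(m_\rho)$. Poisson's formula reads
\[
b_\rho(t,x)=\int_{|y|<1}\big(g(x+ty)+ty\cdot\nabla g(x+ty)\big)\,d\sigma(y),\qquad d\sigma=\frac{dy}{2\pi\sqrt{1-|y|^2}} .
\]
The probability measure $\sigma$ gives mass at most $C\varrho^{3/2}$ to any disc of radius $\varrho$. Summing over dyadic annuli, we get
\begin{equation}\label{sigma}
\int_{|y-y_0|\le\varrho}|y-y_0|^{-5/4}\,d\sigma(y)\le C\min(\varrho,1)^{1/4}
\end{equation}
for all $y_0\in\R^2$ and $\varrho>0$.

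Let $\mu=m_\rho(x+ty)$, so that $\mu\le\ell$. For $r\le\ell$, Lemma \ref{scale} and \eqref{slow} give $|ra'(r)|\le3\e(\ell)(\ell/r)^{1/4}$. Hence the integrand in Poisson's formula differs from $a(\ell)$ by at most $C\e(\ell)(\ell/\mu)^{5/4}$. If $t\le\ell/4$, then $\mu\ge\max(|x|-t,\rho/2)\ge\ell/8$. If $t>\ell/4$, then $\mu\ge\frac\ell4|y+x/t|$ and we apply \eqref{sigma}. This proves the first assertion.

The integrands for $b_\rho$ and $b_0$ differ only where $|x+ty|\le\rho$. For $z$ in a compact subset of $\K\setminus\{0\}$ and small $\rho$, this can only happen when $t$ is bounded below. Then \eqref{sigma} gives $b_\rho-b_0=O(\rho^{1/4})$.
\end{proof}

The next proposition is the main tool. It provides a free wave $\psi$ for which the source $e^\psi$ has an arbitrarily large mass, and yet acts only weakly on itself.

\begin{prop}\label{array}
For every $Q>0$ there are a smooth real free wave $\psi$ on $\R^{1+2}$, whose data at $t=0$ are supported in $\{\frac12\le|x|\le2\}$, and an open set $\Sigma\subset\{|t-1|\le\frac1{10},\ |x|\le\frac15\}$, such that
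\begin{gather}
|\psi(z)|\le(1+|z|)^{-1/4}\qquad\text{for }z\notin\Sigma,\label{A1}\\
\int_\Sigma e^{\psi}\,dz=Q,\label{A2}\\
G*(\mathbf 1_\Sigma\, e^{\psi})\le1\qquad\text{on }\Sigma.\label{A3}
\end{gather}
\end{prop}

\begin{proof}
Fix a radial function $\zeta\in C_c^\infty(\{1<|\xi|<2\})$ with $\zeta\ge0$ and $\int\zeta=1$. The free wave
\[
\phi(t,x)=\int\cos(t|\xi|)\cos(x\cdot\xi)\,\zeta(\xi)\,d\xi
\]
satisfies $1-2|z|^2\le\phi(z)\le1$. By stationary phase, for all $\alpha$ and $k$,
\begin{equation}\label{decay}
|\p^\alpha\phi(t,x)|\le C_{\alpha,k}(1+|t|)^{-1/2}\big(1+\big||x|-|t|\big|\big)^{-k}.
\end{equation}
Let $\delta=1/100$, let $s>0$ be small, and set
\[
\lambda=s^{1/2+2\delta},\qquad w=s^{1-\delta},\qquad \Gamma=\lambda\mathbb Z^2\cap\{|y|\le\tfrac18\}.
\]
Thus $s\ll w\ll\lambda$, and $J=\#\Gamma$ is comparable to $s^{-1-4\delta}$. For $y\in\Gamma$, let $B_y$ be the open ball of $\R^3$ with center $z_y=(1,y)$ and radius $2w$. Put
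\[
\Sigma=\bigcup_{y\in\Gamma}B_y,\qquad\Psi(z)=\sum_{y\in\Gamma}\phi\Big(\frac{z-z_y}s\Big).
\]

\medskip\noindent\textbf{Step 1: The waves do not add up.}
Write $\tau=|t-1|$. We show that
\begin{gather}
\Psi(z)=\phi\big((z-z_y)/s\big)+O(s)\qquad\text{on }B_y,\label{in}\\
|\Psi(z)|\le Cs^{\delta/2}(1+\tau)^{-1/4}\qquad\text{outside }\Sigma.\label{out}
\end{gather}
Let $\nu$ be the number of points $y\in\Gamma$ in the annulus $\big||x-y|-\tau\big|<w/2$. By \eqref{decay}, the other points of $\Gamma$ contribute $O(s(1+\tau)^{-1/2})$ in total. If $z\in B_y$, no point other than $y$ lies in the annulus, and \eqref{in} follows. For \eqref{out} we have to bound $\nu\,(s/\tau)^{1/2}$ when $z\notin\Sigma$.

Suppose first that $\tau\le\lambda/4$. Then $\nu\le1$. If $\nu=1$, then $\tau\ge w/2$ because $z\notin\Sigma$. This gives the bound $Cs^{\delta/2}$.

Now let $\tau>\lambda/4$. The points counted by $\nu$ lie within $w/2$ of an arc of a circle of radius $\tau$, and this arc has length at most $C\min(\tau,1)$. Hence $\nu\le C\min(\tau,1)/\lambda$, and
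\[
\nu\,(s/\tau)^{1/2}\le Cs^{-2\delta}\min(\tau,\tau^{-1})^{1/2}.
\]
This implies \eqref{out} when $\tau\le s^{6\delta}$ or $\tau\ge s^{-12\delta}$.

In the remaining range, cut the arc into at most $C\min(\tau,1)s^{-2/5}$ pieces of length at most $s^{2/5}$. The $w/2$-neighborhood of a piece lies in a rectangle of area at most
\[
Cs^{2/5}\big(s^{4/5}\tau^{-1}+w\big)\le Cs^{6/5-6\delta}<\lambda^2/2 .
\]
A nondegenerate triangle with vertices in $\lambda\mathbb Z^2$ has area at least $\lambda^2/2$. So the points of $\Gamma$ in this rectangle are collinear. A line meets the annulus in at most two segments, each of length at most $C\sqrt{\tau w}$. Each piece therefore accounts for at most $C(1+\sqrt{\tau w}/\lambda)=C(1+\tau^{1/2}s^{-5\delta/2})$ points. It follows that
\[
\nu\,(s/\tau)^{1/2}\le Cs^{1/10-5\delta/2}\le Cs^{7\delta/2}\le Cs^{\delta/2}(1+\tau)^{-1/4},
\]
where we used $\tau\le s^{-12\delta}$ at the end. This proves \eqref{out}.

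\medskip\noindent\textbf{Step 2: Localization of the data.}
Multiply the data of $\Psi$ at $t=0$ by a fixed smooth cutoff supported in $\{\frac12\le|x|\le2\}$ and equal to $1$ on $\{\frac34\le|x|\le\frac54\}$. Let $\tilde\Psi$ be the free wave with these new data. By \eqref{decay}, the discarded data are $O(s)$ in every Schwartz seminorm. The standard decay estimate for free waves gives $|\tilde\Psi-\Psi|\le Cs(1+|t|)^{-1/2}$. So $\tilde\Psi$ also satisfies \eqref{in} and \eqref{out}. In addition, it vanishes for $|x|>|t|+2$.

\medskip\noindent\textbf{Step 3: Choice of the amplitude.}
For $1\le H\le H_1:=10\log(1/s)$, let $I(H)=\int_\Sigma e^{H\tilde\Psi}dz$. As $s\to0$, we have $I(1)\le CJw^3\to0$. Integrating only over the balls $|z-z_y|\le sH^{-1/2}$, we find
\[
I(H)\ge cJs^3H^{-3/2}e^H .
\]
In particular $I(H_1)\to\infty$. So, for small $s$, there is $H\in[1,H_1]$ with $I(H)=Q$. Then $\psi=H\tilde\Psi$ satisfies \eqref{A2}, and
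\[
e^H\le CQH^{3/2}s^{-2+4\delta}.
\]
Since $Hs^{\delta/2}\to0$, property \eqref{A1} follows from \eqref{out} and the support of $\tilde\Psi$.

Finally, let $z\in B_y$. The other balls do not meet the backward cone of $z$, because $\lambda>8w$. Hence, by \eqref{in} and \eqref{ball},
\[
G*(\mathbf 1_\Sigma\,e^\psi)(z)\le Ce^Hw^2\le CQH_1^{3/2}s^{2\delta}.
\]
This is less than $1$ when $s$ is small enough in terms of $Q$.
\end{proof}

\section{Uniqueness in the critical case}
\begin{proof}[Proof of Proposition \ref{uniq}]
Let $u$ and $\tilde u$ be energy solutions with the same data. The set $\{u(t):0\le t\le T\}$ is compact in $H^1_0$. Given $\beta>0$, we can therefore write $u(t)=g+v$, where $g$ belongs to a fixed finite subset of $C_c^\infty(\Omega)$ and $2\beta\|v\|_{H^1}^2\le4\pi$. Since
\[
e^{\beta u^2}-1\le e^{2\beta g^2}\big(e^{2\beta v^2}-1\big)+\big(e^{2\beta g^2}-1\big),
\]
inequality \eqref{MT} shows that $e^{\beta u^2}-1$ is bounded in $L^1(\Omega)$, uniformly in $t$. The same holds for $\tilde u$. Taking $\beta=4\alpha$, we see that $V=e^{\alpha u^2}+e^{\alpha\tilde u^2}-2$ is bounded in $L^4(\Omega)$. Thus
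\[
\|f(u)-f(\tilde u)\|_{L^2}\le C\|(1+V)(u-\tilde u)\|_{L^2}\le C'\|u-\tilde u\|_{H^1},
\]
with $C'$ independent of $t$. The linear energy estimate and Gronwall's lemma give $u=\tilde u$.
\end{proof}

\section{Local existence with finitely many arrays}
Let $R\ge20$ and $Q>0$; they will be fixed in Section 6. Let $\psi$ and $\Sigma$ be given by Proposition \ref{array}. Put
\[
r_n=R^{-n},\qquad\e_n=\e(r_n),\qquad\psi_n(z)=\e_n\psi(z/r_n),\qquad\Sigma_n=r_n\Sigma .
\]
Let $n_0$ be the least integer with $3r_{n_0}\le r_*$. For $n\ge n_0$, the sets $\Sigma_n$ are disjoint and lie in $\K$. The data of the $\psi_n$ are supported in disjoint annuli contained in $\{|x|\le r_*\}$.

Let $N>n_0$ and $\theta\in[0,1]$. Take $\rho=r_N$, and set $\theta_n=1$ for $n<N$ and $\theta_N=\theta$. Consider the smooth free wave
\[
U=U_{N,\theta}=b_\rho+\sum_{n=n_0}^N\theta_n\psi_n .
\]
Define $\Theta(z)=\theta_n\psi(z/r_n)$ if $z\in\Sigma_n$ with $n_0\le n\le N$, and $\Theta(z)=0$ elsewhere. Note that
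\begin{equation}\label{ell}
r_n/2\le\ell\le3r_n\qquad\text{on }\Sigma_n,\quad n_0\le n\le N .
\end{equation}

\begin{lem}\label{free}
There is an absolute constant $C_0$ such that
\[
|U-a(\ell)-\e(\ell)\Theta|\le C_0\,\e(\ell)\qquad\text{on }\K .
\]
\end{lem}

\begin{proof}
The term $b_\rho$ is handled by Lemma \ref{base}. By finite speed of propagation, $\psi_n(z)=0$ unless $r_n\le2(t+|x|)$. In that case $r_n\le2\ell$, and $\ell\le5|z|$ because $\rho\le r_n$. If moreover $z\notin\Sigma_n$, then \eqref{A1} and \eqref{slow} with $\gamma=1/8$ give
\[
|\psi_n(z)|\le C\e(\ell)(r_n/\ell)^{1/8}.
\]
The sum of these terms is at most $C\e(\ell)$.

There remains at most one index $n$, for which $z\in\Sigma_n$. By \eqref{ell} and \eqref{slow}, the ratio $\e_n/\e(\ell)$ is as close to $1$ as we wish when $r_*$ is small. So we may assume that $|\e_n-\e(\ell)|\,\|\psi\|_{L^\infty}\le\e(\ell)$.
\end{proof}

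\begin{prop}\label{local}
For $r_*$ small, the equation has a smooth solution $u=u_{N,\theta}$ in $\K$ with the same data as $U$, and it depends continuously on $\theta$. Write
\[
u=U-\e(\ell)D,\qquad\text{that is,}\qquad\e(\ell)D=G*f(u).
\]
Then $0\le D\le B$, where $B$ depends only on $\psi$. Moreover, there is an absolute constant $C_1$ such that
\begin{equation}\label{source}
C_1^{-1}\le\frac{f(u)}{\kappa\,\e(\ell)\,\ell^{-2}\,e^{\Theta-D}}\le C_1\qquad\text{on }\K .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{free}, $U\ge s_0$ on $\K$ when $r_*$ is small. Let $\tilde f$ be a smooth, positive, nondecreasing function which is constant near $\pm\infty$ and equals $f$ on $[s_0,\max_{\K,\theta}U]$. Since all derivatives of $\tilde f$ are bounded, Picard iteration gives a smooth solution of
\[
u=U-G*\tilde f(u)\qquad\text{in }\K,
\]
depending continuously on $\theta$. As $G\ge0$, we have $u\le U$. Hence, by Lemma \ref{free} and \eqref{liou},
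\[
0<\tilde f(u)\le f(U)\le2e^{C_0+\|\psi\|_{L^\infty}}\e(\ell)\ell^{-2}.
\]
Now \eqref{duh} gives $0\le D\le B:=Ce^{C_0+\|\psi\|_{L^\infty}}$.

Therefore $u=a(\ell)+\e(\ell)v$, where $|v-(\Theta-D)|\le C_0$ and $|v|\le C_0+\|\psi\|_{L^\infty}+B$. The last bound does not depend on $r_*$, $N$ or $\theta$. Decreasing $r_*$ if necessary, we obtain $u\ge s_0$, so that $\tilde f(u)=f(u)$. We also obtain \eqref{source} from \eqref{liou}, with $C_1=2e^{C_0}$.
\end{proof}

The functions $\e(r)/r$ and $\e(r)/r^2$ are decreasing. So the same argument gives the bounds
\begin{equation}\label{dom}
0<f(u)\le C'\,\frac{\e(t+|x|)}{(t+|x|)^2},\qquad0\le F(u)\le C'\,\frac{\e(|x|)^2}{|x|^2}\qquad\text{on }\K .
\end{equation}
Here and below, $C'$ may depend on $\psi$ and on the functions $g_0,g_1$ of Section 6, but not on $r_*$, $N$ or $\theta$.

\section{Non-uniqueness in the supercritical case}
We now assume (H1) and (H2) and prove Theorem \ref{main}.

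\medskip\noindent$\bullet$ \textbf{\emph{Step 1: Alternation.}}
Let $\theta\in\{0,1\}$ and put $N'=N-1+\theta$. The arrays present in $U$ are then those of index $n_0\le n\le N'$, and $\Sigma_{N'}$ is the earliest. We measure the activity of the $n$-th array by
\[
p_n=\frac\kappa R\int_\Sigma\exp\big(\psi(z)-D(r_nz)\big)\,dz\qquad(n_0\le n\le N'),
\]
and we set $p_n=0$ for $n>N'$.

\begin{lem}
There is an absolute constant $C_2\ge1$ such that, for $n_0\le n\le N'$,
\begin{equation}\label{rec}
C_2^{-1}p_{n+1}\le D\le C_2\kappa+C_2\sum_{k\ge0}(2/R)^k\,p_{n+1+k}\qquad\text{on }\Sigma_n .
\end{equation}
\end{lem}

\begin{proof}
Let $z\in\Sigma_n$ and $\ell=\ell(z)$. We split the integral $\e(\ell)D(z)=G*f(u)(z)$, whose integrand is nonnegative, and use \eqref{source} on each part.

The sets $\Sigma_j$ with $j<n$ lie at later times and do not contribute. Outside $\bigcup_{n_0\le j\le N'}\Sigma_j$ we have $\Theta=0$, so this region contributes at most $C\kappa\e(\ell)$ by \eqref{duh}. The set $\Sigma_n$ contributes at most $C\kappa\e(\ell)$, by \eqref{ell} and the rescaled form of \eqref{A3}.

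Now let $n<j\le N'$ and $z'\in\Sigma_j$. Since $R\ge20$, we have $0.8\,r_n\le t-t'\le1.1\,r_n$ and $|x-x'|\le0.3\,r_n$. Thus $G(z-z')$ is comparable to $1/r_n$. Up to absolute factors, the contribution of $\Sigma_j$ is therefore
\[
\frac1{r_n}\,\kappa\,\e_j\,r_j\int_\Sigma\exp\big(\psi(z')-D(r_jz')\big)\,dz'=\e_j\,R^{\,n+1-j}\,p_j .
\]
Finally, \eqref{slow} with $R^\gamma\le2$ gives $c\,2^{n-j}\le\e_j/\e(\ell)\le C\,2^{j-n}$. Adding up the contributions proves the upper bound. Keeping only $j=n+1$ proves the lower bound.
\end{proof}

We can now fix the parameters. Let $\kappa=1/(2C_2)$. Choose $P$ so large that $L=P/(eC_2)$ satisfies
\[
L\ge2,\qquad C_2Pe^{-L}\le\tfrac14 .
\]
Then choose $R\ge20$ so large that $C_2P\sum_{k\ge1}(2/R)^k\le\frac14$. Set $Q=PR/\kappa$. This determines $\psi$. The radius $r_*$ is any sufficiently small positive number.

By \eqref{A2} and $D\ge0$, we have $p_j\le P$ for all $j$. So \eqref{rec} gives
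\[
C_2^{-1}p_{n+1}\le D\le\tfrac34+C_2\,p_{n+1}\qquad\text{on }\Sigma_n .
\]
We deduce that, on $\Sigma_n$,
\begin{equation}\label{alt}
D\le1\quad\text{if $N'-n$ is even},\qquad D\ge L\quad\text{if $N'-n$ is odd}.
\end{equation}
Indeed, this holds for $n=N'$ because $p_{N'+1}=0$, and we argue by downward induction. If $D\le1$ on $\Sigma_{n+1}$, then $p_{n+1}\ge P/e$, so $D\ge L$ on $\Sigma_n$. If $D\ge L$ on $\Sigma_{n+1}$, then $p_{n+1}\le Pe^{-L}$, so $D\le1$ on $\Sigma_n$.

Passing from $\theta=0$ to $\theta=1$ changes the parity of $N'$. Since $D$ is continuous in $\theta$, we obtain from \eqref{alt} the following.

\begin{lem}\label{ivt}
Let $n\ge n_0$, $z_*\in\Sigma_n$ and $\omega\in[1,2]$. For every $N>n$ there is $\theta\in[0,1]$ such that the solution $u_{N,\theta}$ satisfies $D(z_*)=\omega$.
\end{lem}

\medskip\noindent$\bullet$ \textbf{\emph{Step 2: The initial data.}}
Pairs of functions in $C_c^\infty(\Omega)$ are dense in $\E$. To see this, truncate the first component at a large height, which does not increase $F$, and approximate the result in $H^1_0$ by uniformly bounded test functions. Fix such a pair $(g_0,g_1)$.

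Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put $\chi(x)=\chi_0(\log|x|/\log r_*)$. Then $\chi=1$ for $|x|\le r_*$ and $\chi=0$ for $|x|\ge\sqrt{r_*}$. Define
\begin{equation}\label{data}
\begin{aligned}
u_0&=(1-\chi)g_0+\chi\,a(|x|)+\sum_{n\ge n_0}\psi_n(0,\cdot),\\
u_1&=(1-\chi)g_1+\sum_{n\ge n_0}\p_t\psi_n(0,\cdot).
\end{aligned}
\end{equation}
These data are smooth away from the origin and agree with $(g_0,g_1)$ for $|x|\ge\sqrt{r_*}$. On the support of the data of $\psi_n$, the quantities $r_n$ and $\e_n$ are comparable to $|x|$ and $\e(|x|)$. So, for $|x|\le\sqrt{r_*}$, Lemma \ref{scale} gives
\begin{equation}\label{size}
|\nabla u_0|^2+|u_1|^2+F(u_0)\le C'\Big(1+\frac{\e(|x|)^2}{|x|^2}+|\nabla\chi|^2a(|x|)^2\Big).
\end{equation}
By \eqref{finite}, the function $\e(|x|)^2|x|^{-2}$ is integrable near the origin, and
\[
\int|\nabla\chi|^2a(|x|)^2\,dx\le C\,\frac{a(r_*)^2}{|\log r_*|}\longrightarrow0\qquad\text{as }r_*\to0 .
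\]
Hence $(u_0,u_1)\in\E$, and $(u_0,u_1)\to(g_0,g_1)$ in $\E$ as $r_*\to0$. The data \eqref{data} thus form a dense subset of $\E$. We now fix $r_*$.

\medskip\noindent$\bullet$ \textbf{\emph{Step 3: Approximation by smooth solutions.}}
Choose smooth data, compactly supported in $\Omega$, that agree with $(u_0,u_1)$ for $|x|\ge r_*/4$. They generate a smooth solution $u^{\rm out}$ on some interval $[-T,T]$, with $T\le r_*/4$, whose support stays in a compact subset of $\Omega$.

The data of $u_{N,\theta}$ agree with $(u_0,u_1)$ for $2r_N\le|x|\le r_*$. For large $N$, finite speed of propagation shows that $u_{N,\theta}=u^{\rm out}$ in the region $r_*/4+t<|x|<r_*-t$, $0\le t\le T$. We extend $u_{N,\theta}$ by $u^{\rm out}$ outside $\K$. This gives a smooth solution of \eqref{nlw} on $[0,T]\times\Omega$ with data in $C_c^\infty(\Omega)$. These data differ from $(u_0,u_1)$ only for $|x|\le2r_N$, where they also obey the bound \eqref{size}. So they converge to $(u_0,u_1)$ in $\E$ as $N\to\infty$, uniformly in $\theta$.

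\begin{lem}\label{limit}
Let $u^N=u_{N,\theta(N)}$, with arbitrary $\theta(N)\in[0,1]$. A subsequence of $(u^N)$ converges to an energy solution $u$ with data $(u_0,u_1)$. The convergence holds in $C([0,T],\E)$, and locally uniformly on $([0,T]\times\Omega)\setminus\{0\}$.
\end{lem}

\begin{proof}
By Lemma \ref{base} and \eqref{A1}, the free waves $U_{N,\theta(N)}$ converge locally uniformly on $\K\setminus\{0\}$ to
\[
U_\infty=b_0+\sum_{n\ge n_0}\psi_n .
\]
Consider $G*f(u^N)$ on a compact subset of $\K\setminus\{0\}$. By \eqref{dom} and \eqref{ball}, the part of the source in $|z'|\le\varrho$ contributes $O(\varrho^{1/2})$, uniformly in $N$. The rest of the source is uniformly bounded. Its convolution with the locally integrable function $G$ is therefore bounded and equicontinuous. By Ascoli's theorem, a subsequence of $(u^N)$ converges locally uniformly away from the origin to a function $u$.

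By \eqref{dom} and dominated convergence, $f(u^N)\to f(u)$ in $L^1([0,T]\times\Omega)$. So $u$ solves the equation. The energies $E(u^N)$ are constant in time and tend to the energy $E_0$ of $(u_0,u_1)$. Thus $(u^N,\p_tu^N)$ is bounded in $H_0^1\times L^2$. For $\varphi\in C_c^\infty(\Omega)$, the functions
\[
\frac{d^2}{dt^2}\langle u^N,\varphi\rangle=\langle u^N,\Delta\varphi\rangle-\langle f(u^N),\varphi\rangle
\]
converge in $L^1(0,T)$. It follows that $(u,\p_tu)$ is weakly continuous in $H^1_0\times L^2$ and takes the data $(u_0,u_1)$. It also follows that, whenever $t_N\to t$ in $[0,T]$,
\begin{equation}\label{weak}
(u^N,\p_tu^N)(t_N)\rightharpoonup(u,\p_tu)(t)\qquad\text{in }H_0^1\times L^2 .
\end{equation}
The majorant of $F(u^N)$ in \eqref{dom} is integrable in $x$ and independent of $t$ and $N$. Hence $F(u)\in C([0,T],L^1)$, and
\begin{equation}\label{pot}
F(u^N(t_N))\to F(u(t))\qquad\text{in }L^1(\Omega).
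\end{equation}
In particular $E(u,t)\le E_0$ for all $t$.

For $t'>0$, the function $f(u)$ is bounded and compactly supported on $[t',T]\times\Omega$. The linear energy identity then shows that $E(u,t)$ is constant on $(0,T]$. By weak lower semicontinuity as $t\to0$, this constant is at least $E_0$. So $E(u,t)=E_0$ on $[0,T]$.

Together with \eqref{pot}, this shows that the norms $\|\nabla u^N(t_N)\|_{L^2}^2+\|\p_tu^N(t_N)\|_{L^2}^2$ converge to the corresponding norm of $u$ at time $t$. All supports lie in a fixed compact set, so the convergence in \eqref{weak} is strong. For the same reason, the weak continuity of $(u,\p_tu)$ is strong continuity. Since the sequence $t_N\to t$ was arbitrary, $u^N\to u$ in $C([0,T],\E)$.
\end{proof}

\medskip\noindent$\bullet$ \textbf{\emph{Step 4: The limits are distinct.}}
Let $\mathcal S$ be the set of all limits given by Lemma \ref{limit}. Its elements are energy solutions with the data \eqref{data}, and they satisfy assertions (2) and (3) of Theorem \ref{main}.

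Given $T'\in(0,T]$, choose $n$ with $\Sigma_n\subset\{t<T'\}$ and a point $z_*=(t_*,x_*)\in\Sigma_n$. For $\omega\in[1,2]$, take $\theta(N)$ as in Lemma \ref{ivt}. Lemma \ref{limit} provides $u^\omega\in\mathcal S$ with
\[
u^\omega(z_*)=U_\infty(z_*)-\omega\,\e(t_*+|x_*|).
\]
The functions $u^\omega$ are continuous at $z_*$ and take different values there. So they are pairwise distinct on $[0,T']$. This proves (1) and completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Theorem \ref{branch}]
Take $g_0=g_1=0$, so that the data \eqref{data} have arbitrarily small energy. Estimate \eqref{A1} holds throughout $\{t\le0\}$, and $b_\rho$ is even in $t$. So Lemma \ref{free}, Proposition \ref{local} and Lemma \ref{limit} apply to negative times, with $t$ replaced by $|t|$ and with $\Theta=0$. They give an energy solution $u^-$ on $[-T,0]$ which takes the values $(u_0,u_1)$ at $t=0$. It is compactly supported, and continuous for $t<0$. Join $u^-$ to each of the solutions $u^\omega$, and translate time by $T$.
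\end{proof}

\begin{rem}
Hypothesis (H2) was used only to make the energy finite. The nonlinearity $f(s)=s(e^{4\pi s^2}-1)$ of \cite{IJ} satisfies (H1), with $\e(r)$ comparable to $|\log r|^{-1/2}$. For this $f$, Step 1 and the locally uniform convergence in Lemma \ref{limit} still give a continuum of solutions of $u=U_\infty-G*f(u)$ in $\K$, continuous away from the origin. Their common data satisfy
\[
|\nabla u_0|+|u_1|\le C'\,|x|^{-1}\big|\log|x|\big|^{-1/2}.
\]
The square of the right-hand side fails to be integrable only by an iterated logarithm. So, for the critical equation, the uniqueness given by Proposition \ref{uniq} breaks down just outside the energy space.
\end{rem}

\end{document}
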